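\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{q}[thm]{Question}

\newcommand{\bdry}{\partial}
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\s}{\vskip.12in}
\newcommand{\n}{\noindent}
\newcommand{\be}{\begin{enumerate}}
\newcommand{\ee}{\end{enumerate}}

\begin{document}
\title{A finite gluing theorem for tight contact structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Honda's gluing theorem classifies the tight contact structures on a handlebody by a search through a finite graph. For other manifolds his graph is usually infinite. We prove that a finite graph of explicit size suffices for every compact irreducible 3-manifold with nonempty boundary and no incompressible torus, and for every dividing set on its boundary. This gives algorithms which test tightness, test isotopy of tight structures, and list the tight structures. We also show that testing tightness is PSPACE-complete already for handlebodies.
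\end{abstract}
\maketitle

\section{Introduction}

Every compact contact 3-manifold can be assembled from tight balls, and the difficulty is to tell whether the result is tight. Honda \cite{H2} reduced this question, together with the classification problem, to the study of a graph. Its vertices are the possible states of a cutting surface, and its edges are bypass moves. For a handlebody cut along disks the graph is finite, and one obtains an algorithm. For other cutting surfaces it is usually infinite, and a search through it need not end.

Theorem \ref{main} removes this obstacle for all compact irreducible $M$ with nonempty boundary and no incompressible torus. (Boundary-parallel incompressible tori are also excluded.) This class contains the handlebodies, the products $\Sigma\times I$ of genus at least two, and all compact hyperbolic manifolds with totally geodesic boundary. We drill a system of Legendrian arcs out of $M$ so as to leave a handlebody. These arcs may have to be stabilized before an overtwisted disk or an isotopy can be seen in their complement. We give an explicit bound on how much twisting is ever needed.

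The closest earlier result is the finiteness theorem of Colin, Giroux and Honda \cite{CGH}, whose version with boundary covers these manifolds. It does not say which of the finitely many candidates are tight or which are isotopic, and its authors ask for effective estimates. Explicit classifications exist in special cases, such as solid tori \cite{H1,LZ} and extremal structures on $\Sigma\times I$ \cite{HKM}, and Dynnikov and Prasolov \cite{DP} have an algorithm for comparing Legendrian knots in $S^3$. We know of no earlier algorithm for the class considered here.

In Section \ref{examples} we (1) work out the decomposition of $\Sigma\times I$, and (2) prove that tightness on handlebodies is PSPACE-complete, so that Honda's search cannot be replaced by a polynomial-time test unless $\mathrm{P}=\mathrm{PSPACE}$. One would like an algorithm for all compact 3-manifolds. We do not obtain one: closed manifolds and manifolds with incompressible tori are not covered.

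\subsection{Convex surfaces and bypasses}

Manifolds are oriented, and contact structures are positive and co-oriented. We use convex surface theory as in \cite{Gi,H1,H2}, and apply Giroux flexibility and Legendrian realization without comment. We write $\T(M,\Gamma)$ for the set of isotopy classes, rel boundary, of tight contact structures with convex boundary and dividing set $\Gamma$. By Eliashberg's theorem \cite{El}, a ball carries exactly one such structure if $\Gamma$ is connected, and none otherwise.

An {\it arc of attachment} is an arc which meets the dividing set transversely at its two ends and at one interior point. To {\it dig} a bypass is to remove its layer from the manifold. The following facts are in \cite[\S1]{H2}.

\begin{lemma}[Honda]\label{ball}
Let $a$ be an arc of attachment on the boundary of a tight ball $B$. Exactly one of the following holds.
\be
\item $B$ contains a bypass along $a$. Digging it leaves the dividing set connected. A bypass attached along $a$ from the outside disconnects the dividing set, and the union of the two layers is overtwisted.
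\item $B$ contains no bypass along $a$. Digging one would disconnect the dividing set. A bypass attached from the outside leaves $B$ tight.
\ee
\end{lemma}

Also, suppose an arc of attachment lies in a disk without closed dividing curves, and does not meet three different dividing arcs of that disk. Then a bypass along it is either trivial, with $I$-invariant layer, or creates a contractible dividing curve and hence an overtwisted disk.

Along a Legendrian corner, the dividing curves of the two surfaces end at alternating points. Under {\it edge-rounding}, a dividing curve which crosses the corner always shifts by half a step to the same side, as seen from outside by someone traveling along it. We call this side the {\it right}.

\subsection{State transitions on handlebodies}

Let $H$ be a handlebody with convex boundary, cut into balls by disjoint disks $D_1,\dots,D_k$ whose boundaries are Legendrian and meet the dividing set. A {\it configuration} is a choice of dividing set without closed curves on each $D_j$. We call its arcs {\it chords}. A configuration is {\it potentially allowable} if, after edge-rounding, each ball has connected dividing set. It then defines a contact structure on $H$ whose balls are tight. A {\it state transition} from such a configuration digs a bypass out of one ball along some $D_j$, as permitted by Lemma \ref{ball}, and reattaches it on the other side of $D_j$.

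A {\it cutting} of a contact structure $\eta$ on $H$ is a system of convex disks isotopic rel boundary to $\bigcup D_j$. A {\it move} on cuttings is either a contact isotopy, or the passage of one disk across a bypass which lies in one of the balls.

\begin{thm}[Honda {\cite[\S2]{H2}}]\label{honda}
\be
\item[]
\item Tight structures on $H$, up to isotopy, correspond bijectively to those components of the graph of state transitions in which every configuration is potentially allowable. Every other potentially allowable configuration is overtwisted.
\item Let $\D$ be a cutting of $\eta$ with tight balls. If $\eta$ is tight, every other cutting can be reached from $\D$ by moves. If $\eta$ is overtwisted, some cutting with an overtwisted ball can be reached from $\D$ by moves.
\ee
\end{thm}

Honda states (1) for a single ball; his general theorem allows several. Part (2) is the geometric form of his proof, and rests on Colin's isotopy discretization \cite{Co}.

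\subsection{Angled decompositions}

A {\it decomposition} of $M$ consists of disjoint properly embedded arcs $\ell_1,\dots,\ell_r$, together with disjoint disks $D_1,\dots,D_k$ which cut the exterior $H$ of the arcs into balls. Let $A_i\subset\bdry H$ be the annulus along $\ell_i$. We require that $\bigcup\bdry D_j$ meet each $A_i$ in a nonempty family of spanning arcs, called {\it sides}. The sides cut the annuli into {\it rectangles}. Let $m$ be the number of rectangles, which is also the number of sides.

Each disk appears twice on the boundaries of the balls, and the two copies are its {\it faces}. The {\it dual graph} of a ball has a vertex for each of its faces and an edge for each of its rectangles. The decomposition is {\it angled} if there are numbers $\theta(R)\in(0,\pi)$, one for each rectangle, such that:
\be
\item[(A1)] $\sum\theta(R)=2\pi$ around each $A_i$;
\item[(A2)] $\sum(\pi-\theta(R))>2\pi$ along each cycle of each dual graph.
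\ee
A handlebody has an angled decomposition with $r=0$.

\begin{prop}\label{angled}
Every compact, connected, irreducible $M$ with nonempty boundary and no incompressible torus has an angled decomposition.
\end{prop}

\begin{proof}
We use Thurston's mirror trick (see \cite[Chapter 19]{Ka} or \cite{Ot}). Triangulate $\bdry M$ so that every cycle of at most four edges bounds one triangle or two adjacent triangles. Make the dual cells into mirrors which meet at right angles. The resulting orbifold is irreducible and atoroidal, and is hyperbolic by Thurston's theorem. Thus the universal cover $\widetilde M$ is a convex right-angled polyhedron in $\mathbf{H}^3$.

Fix one mirror $f$. Let $W$ be generated by $\pi_1(M)$ and the reflections in all faces of $\widetilde M$ which do not lie over $f$. The neighbors of $f$ are orthogonal to it, so $X=W\cdot\widetilde M$ is a convex set bounded by disjoint planes. Take a torsion-free, orientation-preserving, normal subgroup $W_0\subset W$ of finite index. Then $X/W_0$ is a compact hyperbolic manifold with totally geodesic boundary. By Kojima's theorem \cite{Ko} (see also \cite{FP}), it has a canonical decomposition into truncated convex polyhedra, all of whose vertices are strictly hyperideal. Since it is canonical, its lift to $X$ is $W$-invariant. By Bao and Bonahon \cite{BB}, the exterior dihedral angles of such a polyhedron sum to more than $2\pi$ along every cycle of its dual graph.

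Now intersect with $\widetilde M$. The edges which meet its interior give disjoint segments with ends on $\bdry\widetilde M$. The faces which meet its interior give convex polygons, and these cut $\widetilde M$ into convex cells. All of these pieces are compact, so the torsion-free group $\pi_1(M)$ permutes them freely. Pass to the quotient, and push apart any polygons which touch along $\bdry M$. This gives a decomposition of $M$, and its dihedral angles satisfy (A1). The dual graph of a cell is a subgraph of the dual graph of a polyhedron, which gives (A2).
\end{proof}

\subsection{Stabilizations}

Fix a decomposition of $M$ and a dividing set $\Gamma_{\bdry M}$. After an isotopy, the ends of the $\ell_i$ lie on $\Gamma_{\bdry M}$, and each $\bdry D_j$ meets $\Gamma_{\bdry M}$ outside the annuli. Let $g$ be the total number of these intersection points. Choose one rectangle in each $A_i$, the {\it seam}. Arrange that $\Gamma_{\bdry M}$ meets both circles of $\bdry A_i$ only in the seam, and that all sides begin and end in the positive region.

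For $n=(n_1,\dots,n_r)$ with all $n_i\geq1$, let $\Gamma_n$ be the dividing set on $\bdry H$ which occurs when $H$ is the exterior of standard neighborhoods of Legendrian arcs, with twisting $-n_i$ along the sides in $A_i$. Thus $\Gamma_n\cap A_i$ consists of two spirals, which meet each side in $2n_i$ points. Number these points from one end of $A_i$. Then $\Gamma_n$ preserves the numbers across every rectangle except the seam, where it shifts them by two. The {\it level} is $|n|=\sum n_i$.

A contact structure $\eta$ on $(H,\Gamma_n)$ extends to a structure $\xi(\eta)$ on $M$ by filling in tight balls along the $A_i$. Stabilizing $\ell_i$ attaches a layer to $H$ along $A_i$. This gives a {\it stabilization} $S_i^\pm\eta$ with $n_i$ increased by one, and $\xi(S_i^\pm\eta)$ is isotopic to $\xi(\eta)$.

Call a spanning arc of $A_i$ {\it taut} if it is parallel to the sides and meets $\Gamma_n$ in $2n_i$ points. An {\it edge arc} is an arc of attachment contained in a taut arc. Digging a bypass $b$ along an edge arc lowers $n_i$ by one, and gives a structure $\eta^b$ of which $\eta$ is a stabilization \cite{H1,EH}.

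The next lemma is the theorem of Fuchs and Tabachnikov \cite{FT} (see also \cite{DG}) in the form we need.

\begin{lemma}\label{stable}
Every contact structure on $(M,\Gamma_{\bdry M})$ is isotopic to some $\xi(\eta)$. Two structures $\xi(\eta)$ and $\xi(\eta')$ are isotopic if and only if $\eta$ and $\eta'$ have a common iterated stabilization. Finally, $\xi(\eta)$ is overtwisted if and only if some iterated stabilization of $\eta$ is overtwisted.
\end{lemma}

\begin{proof}
Given $\xi$, choose a tube around each $\ell_i$ which is thin enough to be tight. Choose a Legendrian core of each tube with $n_i\geq1$, and remove its standard neighborhood. Identify what is left with $H$ by an isotopy inside the tubes, and call the result $\eta$. Two unknotted Legendrian arcs with the same ends in a tight ball have a common stabilization in that ball \cite{EF,H1}. Hence $\eta$ is well defined up to stabilization. By Gray's theorem, its class up to stabilization is locally constant along a path of contact structures. This proves the first two statements. For the third, isotope $\xi$ so that an overtwisted disk misses the tubes.
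\end{proof}

\begin{lemma}\label{rule}
Suppose $\eta$ has a cutting with tight balls and configuration $C$. Then $S_i^\pm\eta$ has a cutting with tight balls whose configuration $S_i^\pm C$ is obtained as follows. Take $j=1$ or $2$, according to the sign. On every side in $A_i$, replace the $j$-th point by three points, and add a boundary-parallel chord around the middle one. One ball of this cutting contains a bypass $b$, along an edge arc in a rectangle other than the seam, with $(S_i^\pm\eta)^b=\eta$.
\end{lemma}

\begin{proof}
In the standard neighborhood $(D^2\times I,\ \cos t\,dx+\sin t\,dy)$ of $\ell_i$, the radial vector field is contact. Extend the disks radially to $\ell_i$. This adds invariant wedges to the balls, so each enlarged ball has a tight neighborhood (an abstract one, if the ball abuts itself). Stabilize $\ell_i$ in a very small neighborhood of one point, carry the disks along, and remove a thin standard neighborhood of the new arc. Each new ball lies in the tight neighborhood of an old one, and so is tight.

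The sides are parallel away from the seam, so near $\ell_i$ the disks may be taken to be parallel copies of one convex surface. Stabilizing the boundary of this surface adds a boundary-parallel chord, which gives the rule. A further parallel copy of this chord gives $b$.
\end{proof}

\section{Finite gluing theorem}

\subsection{Statements}

Fix an angled decomposition of $M$ and a dividing set $\Gamma_{\bdry M}$. If $r=0$, set $L_0=0$. Otherwise set
$$L_0=(m+g)(10m)^{20m}.$$
Let $G_L$ be the finite graph whose vertices are all configurations on $(H,\Gamma_n)$ with $|n|\leq L$. Its edges are the state transitions, and the stabilizations $C\mapsto S_i^\pm C$ of potentially allowable configurations of level less than $L$. A component of $G_L$ is {\it allowable} if all of its vertices are potentially allowable.

\begin{thm}[Finite Gluing/Classification]\label{main}
Let $M$ be a compact, connected, irreducible 3-manifold with nonempty boundary and no incompressible torus, equipped with an angled decomposition and any dividing set $\Gamma_{\bdry M}$. Let $L\geq L_0$.
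\be
\item A potentially allowable configuration of level at most $L$ defines a tight contact structure on $M$ if and only if its component in $G_L$ is allowable.
\item The allowable components of $G_L$ correspond bijectively to the elements of $\T(M,\Gamma_{\bdry M})$.
\ee
\end{thm}

An angled decomposition exists by Proposition \ref{angled}. The case $r=0$ is Honda's theorem for handlebodies, so we assume $r>0$ from now on.

\begin{cor}
There is an algorithm which, given such a triangulated $M$ and a dividing set $\Gamma_{\bdry M}$, finds an angled decomposition and lists one configuration for each element of $\T(M,\Gamma_{\bdry M})$. It decides whether a given configuration is tight, and whether two tight configurations are isotopic. Moreover $\#\T(M,\Gamma_{\bdry M})\leq 2^{4mL_0}$.
\end{cor}

\begin{proof}
Decompositions can be enumerated, (A1) and (A2) are linear conditions, and a homeomorphism with $M$ can be found by searching through Pachner moves. Now construct $G_L$, where $L$ is the maximum of $L_0$ and the levels of the given configurations. For the bound, there are at most $2^{L_0}$ vectors $n$ of level at most $L_0$. Each has at most $2mL_0+g$ chord ends, and hence at most $2^{2mL_0+g}$ configurations.
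\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $X_L$ be the set of isotopy classes of contact structures on the $(H,\Gamma_n)$ with $|n|\leq L$, where all overtwisted ones are identified to a single point $*$. Let $\approx_L$ be the equivalence relation on $X_L$ generated by stabilization. By Theorem \ref{honda}(1) and Lemma \ref{rule}, the classes other than that of $*$ are the allowable components of $G_L$. By Lemma \ref{stable}, the direct limit of the sets $X_L/{\approx_L}$ is $\T(M,\Gamma_{\bdry M})\cup\{*\}$. It therefore suffices to prove that
\begin{equation}\label{goal}
X_{L-1}/{\approx_{L-1}}\ \longrightarrow\ X_L/{\approx_L}\quad\mbox{is bijective for } L>L_0.
\end{equation}
From now on $\eta$ has level $L>L_0$, and $\approx$ means $\approx_{L-1}$.

\s\n
{\bf Idea of the proof:} We show that all ways of destabilizing $\eta$ are equivalent at lower levels. In every cutting we find a taut arc with so many bypasses that one of them survives any move of the cutting. If there were no such arc, nearly all of the dividing set of each ball would consist of tight spirals. The angles forbid this once the level is high.

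\subsubsection{Exchanging two bypasses}

\begin{lemma}[Exchange]\label{exchange}
Let $b$ and $b'$ be disjoint bypasses in $(H,\eta)$, attached along edge arcs in disjoint taut arcs $\alpha$ and $\alpha'$. If both lie on $A_i$, assume $n_i\geq3$. Then $\eta^b\approx\eta^{b'}$.
\end{lemma}

\begin{proof}
Let $\eta''$ be the result of digging both. If the annuli are different, then $\eta^b$ and $\eta^{b'}$ are stabilizations of $\eta''$.

Suppose both lie on $A_i$, and dig $b$ first. The arc $\alpha$ is still taut. Cutting $A_i$ along it gives a disk whose dividing arcs are parallel, and this disk contains the attaching arc of $b'$. There are three cases.
\be
\item The attaching arc meets three different dividing arcs. These are consecutive, and $n_i-1\geq2$, so it is isotopic to an edge arc. Then $\eta^b$ is a stabilization of $\eta''$.
\item The bypass $b'$ is trivial. Then $\eta^b$ is isotopic to $\eta''$.
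\item The bypass $b'$ creates a contractible dividing curve. Then $\eta^b$ is overtwisted.
\ee
The cases are distinguished by the final dividing set on $A_i$, which does not depend on the order of digging. So the same case holds with $b$ and $b'$ interchanged, and the lemma follows.
\end{proof}

\subsubsection{Arcs on the boundary of a tight ball}\label{arcs}

Let $B$ be a tight ball with dividing curve $\Gamma$, and let $\alpha\subset\bdry B$ be an embedded arc transverse to $\Gamma$. The {\it points} of $\alpha$ are its intersections with $\Gamma$, and the first and last of them are {\it extreme}. The subarcs between consecutive points are {\it steps}. A step is positive or negative according to the region of $\bdry B\setminus\Gamma$ which contains it.

At a point $y$ which is not extreme, let $y^+$ and $y^-$ be the other ends of the positive and the negative step. These two steps form an arc of attachment. There are only two arcs of attachment on $\bdry B$ up to isotopy, distinguished by the cyclic order of $y,y^-,y^+$, and exactly one of them carries a bypass in $B$ \cite[\S1]{H2}. Orient $\Gamma$ so that the bypass exists when $(y,y^-,y^+)$ is positively ordered. In this case we call $y$, or its arc of attachment, {\it active}, and otherwise {\it passive}. Active and extreme points are {\it special}. These notions are unchanged if we interchange the signs and reverse $\Gamma$.

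Digging along an active arc $a$ cuts $\Gamma$ into three arcs, and reassembles them in the opposite cyclic order. Hence:
\be
\item[$(\dagger)$] An active arc disjoint from $a$ becomes passive if and only if its three points lie in three different components of $\Gamma\setminus a$.
\ee

Write $[u,v]$ for the arc of $\Gamma$ from $u$ to $v$ in the positive direction. If $u$ and $v$ are joined by a step, the {\it inner end} of $[u,v]$ is $v$ when the step is positive, and $u$ when it is negative.

\begin{lemma}[Nesting]\label{nesting}
If the inner end of $[u,v]$ is passive, then the other step at that point spans a subarc of $[u,v]$, whose inner end is the new point. Thus, following $\alpha$ from the inner end, the steps span nested arcs until a special point is reached. In particular $[u,v]$ contains a special point of $\alpha$.
\end{lemma}

\begin{proof}
By symmetry, assume the step is positive. Since $v$ is passive, $(v,u,v^-)$ is positively ordered, so $v^-\in[u,v]$. The new step is negative, so the inner end of $[v^-,v]$ is $v^-$.
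\end{proof}

\begin{lemma}\label{consecutive}
Let $y$ and $t$ be consecutive among the active points of $\alpha$.
\be
\item On a suitable parallel copy of $\alpha$, the copy of $t$ remains active after digging at $y$.
\item After digging along an active arc $a$ disjoint from $\alpha$, at least one of $y$ and $t$ remains active.
\ee
\end{lemma}

\begin{proof}
(1) By symmetry, assume $t$ lies in the direction of $z=y^-$. Put $x=y^+$, so that the cyclic order is $y,z,x$. If $t=z$, the step arriving at $t$ has both ends in $[y,z]$. Otherwise $z$ is passive, and it is the inner end of $[z,y]$. Positive steps do not cross, so $z^+\in[z,x]$. By Lemma \ref{nesting}, the step arriving at $t$ has both ends in $[z,x]$. In either case, push $\alpha$ to the side which puts both ends of this step in the interior of the arc in question, and apply $(\dagger)$.

(2) Let $I_1,I_2,I_3$ be the components of $\Gamma\setminus a$, where $I_1$ is cut off by the positive step of $a$ and $I_2$ by its negative step. Their cyclic order is $I_2,I_3,I_1$. A positive step of $\alpha$ with one end in $I_1$ has both ends there. The same holds for negative steps and $I_2$.

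Suppose $y$ becomes passive. By $(\dagger)$, we have $y\in I_3$, $y^+\in I_2$ and $y^-\in I_1$. By symmetry, assume $t$ lies in the direction of $x=y^+$. Then $x^-\in I_2$. If $t=x$, two of its three points lie in $I_2$. Otherwise $x$ is passive, so $(x,y,x^-)$ is positively ordered and $[x^-,x]\subset I_2$. The inner end of this arc is $x^-$. By Lemma \ref{nesting}, the step arriving at $t$ has both ends in $I_2$. In either case $t$ remains active.
\end{proof}

\subsubsection{Rich midlines}

Choose once and for all a taut arc in the interior of each rectangle, called its {\it midline}. Consider a cutting of $\eta$ with tight balls. The points of the midlines divide the dividing curve of each ball into {\it gaps}. A chord is {\it returning} if both of its ends lie on one side. (A chord end lies {\it on} a side if it is between two points of $\Gamma_n$ on that side.) A gap is {\it returning} if it runs from a midline across half of the rectangle, along a returning chord, and back across the same half.

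A midline is {\it rich} if it has at least $4$ active points or at least $11$ returning gaps. Its annulus then has $n_i\geq3$.

\begin{lemma}\label{robust}
A rich midline $\alpha$ has an active point. It still has one after one or two bypasses are dug, in succession, along arcs disjoint from $\alpha$.
\end{lemma}

\begin{proof}
If there are $4$ active points, then by Lemma \ref{consecutive}(2) at least two survive the first dig, and at least one survives the second.

Suppose there are $11$ returning gaps. Two digs touch at most $6$ of them, and at most $4$ end at an extreme point. Take one of the remaining gaps. Together with a subarc of $\alpha$, it bounds a disk which meets no other part of a midline. An innermost dividing arc in this disk joins two adjacent points of $\alpha$, neither of them extreme. By Lemma \ref{nesting}, one of them is active.
\end{proof}

The next proposition is the only place where the angles are used.

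\begin{prop}\label{rich}
Every cutting of level greater than $L_0$ with tight balls has a rich midline.
\end{prop}

\begin{proof}
Suppose there is none. Let $P\geq|n|$ be the total number of points on the midlines. This is also the total number of gaps. We will show that $P\leq L_0$.

\s\n
{\bf Step 1. Almost all gaps are ordinary.}
Call a chord {\it ordinary} if it joins two different sides and if, on both of its faces, it continues at both ends across a half-rectangle to a midline. It then gives two {\it ordinary} gaps, one on each face. All other gaps are {\it exceptional}.

There are $(P+g)/2$ chords. At most $g+m$ of them have an end which is not on a side. In each of the $2m$ half-rectangles, at most two points of the side fail to be joined to the midline. Hence each side has at most $10+2$ returning chords. So at most $(g+m)+4m+12m$ chords are not ordinary, and there are at most $g+34m$ exceptional gaps.

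\s\n
{\bf Step 2. Almost all gaps lie in short turns.}
A {\it run} is a maximal sequence $y_0,\dots,y_p$ of consecutive points of a midline in which $y_1,\dots,y_{p-1}$ are passive. There are at most $5m$ special points and at most $4m$ runs. By Lemma \ref{nesting}, the steps of a run span nested arcs $I_0\supset I_1\supset\cdots$, where $I_k$ has ends $y_k$ and $y_{k+1}$. Let $J_k$ be the closure of $I_k\setminus I_{k+1}$. It has ends $y_k$ and $y_{k+2}$, and the $J_k$ have disjoint interiors.

We claim that if $1\leq k\leq p-3$, and the interior of $J_k$ contains no special point, then $J_k$ consists of at most $9m$ gaps. The steps $y_ky_{k+1}$ and $y_{k+2}y_{k+3}$ have the same sign. Any step of that sign which starts inside $J_k$ is trapped between them, and so ends in $J_k\cup J_{k+1}$. Likewise, a step of the other sign ends in $J_{k-1}\cup J_k$. By Lemma \ref{nesting}, no step has both ends inside $J_k$. Thus steps of one sign lead into $J_{k+1}$, and steps of the other sign lead into $J_{k-1}$.

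Suppose some run has two points $z_j$ and $z_{j+2i}$ inside $J_k$. By nesting, $z_{j+2}$ lies on the arc between them which avoids $z_{j+1}$. Since $z_{j+1}\notin J_k$, this arc lies in $J_k$. Then $z_{j+1}$ is joined to the interior of $J_k$ by steps of both signs, so it lies inside both $J_{k-1}$ and $J_{k+1}$, which is impossible. Hence each run has at most two points inside $J_k$, and $J_k$ has at most $8m+1$ gaps. This proves the claim.

Call an arc $J_k$ as in the claim a {\it turn} if it contains no exceptional gap. For $3\leq k\leq p-3$, the point $y_k$ is the initial point of exactly one of $J_{k-2}$ and $J_k$. For a given run, each special point or exceptional gap spoils at most one of the $J_k$. Hence the number of points at which no turn begins is at most
$$4m\,(6+5m+g+34m)\leq180\,m(m+g).$$

Now travel once around each dividing curve. Select the turn which begins at the current point whenever there is one, and otherwise skip one gap. Stop if a turn would overrun the starting point. This selects $N$ turns with disjoint interiors. If $E$ is the number of gaps left uncovered, then
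\begin{equation}\label{count}
E\leq180\,m(m+g)+9m^2\leq200\,m(m+g),\qquad P\leq E+9mN.
\end{equation}

\s\n
{\bf Step 3. Every turn has negative offset.}
Assign {\it heights} to the points of $\Gamma_n$ on each side and midline of $A_i$, so that they increase by one from each point to the next in a common direction. Following $\Gamma_n$ once around $A_i$ advances by two points. By (A1), we may therefore choose the additive constants so that following $\Gamma_n$ across half of a rectangle $R$ changes the height by $\pm\theta(R)/2\pi$. Give each chord end on a side the mean height of the two adjacent points.

As we travel along the dividing curve of a ball, let $u$ be plus or minus the height at each crossing of a side or midline, with the sign chosen so that $u$ increases toward the right. Then $u$ increases by $\frac12$ at every rounded corner. The {\it offset} of an ordinary gap is the change in $u$ along its chord. It has three properties.
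\be
\item It is independent of the direction of travel. Reversing the direction interchanges the two ends and changes the sign of $u$.
\item The two gaps given by one chord have opposite offsets, since the two faces have opposite orientations.
\item Two chords which are adjacent at both ends give equal offsets on a given face.
\ee

Let $J$ be a turn with $\lambda$ gaps. Its ends are two points apart on one midline, and $\Gamma$ crosses the midline in the same direction at both. So $J$ defines a closed walk in the dual graph, through rectangles $R_1,\dots,R_\lambda$. This walk never backtracks, because ordinary chords join different sides. It therefore contains a cycle, and $\sum(\pi-\theta(R_j))>2\pi$ by (A2).

Along $J$ the total change in $u$ is $\pm2$, and $J$ crosses $2\lambda$ corners. If $o(J)$ is the sum of the offsets of its gaps, then
$$o(J)+\lambda+\sum_{j}\pm\frac{\theta(R_j)}{\pi}=\pm2.$$
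Whatever the signs are, it follows that
\begin{equation}\label{negative}
o(J)\leq2-\frac1\pi\sum_j\bigl(\pi-\theta(R_j)\bigr)<0.
\end{equation}

\s\n
{\bf Step 4. There are few turns.}
Label the two faces of each disk $+$ and $-$. A {\it band} is the set of all ordinary chords which join a given pair of sides and have a given offset on the $+$ face. Chords are disjoint, so at most $2m$ pairs of sides are joined. By property (3), the offset can change between successive chords joining the same pair only if a returning chord lies between them. So the number of bands is $q\leq2m+12m=14m$.

Define $v(J)\in\mathbf{Z}^q$ as follows. Its coordinate at a band is the number of times $J$ runs along that band on the $+$ face, minus the number of times it does so on the $-$ face. Then $\|v(J)\|_1\leq9m$. By property (2), $o(J)=\langle v(J),\delta\rangle$, where $\delta$ is the vector of offsets of the bands. By (\ref{negative}), the system
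$$\langle v(J),w\rangle\geq1\quad\mbox{for all selected turns }J$$
has a real solution, namely a negative multiple of $\delta$.

If $N>0$, the system also has a basic solution $w$. This is obtained by setting some coordinates equal to zero and solving a nonsingular square subsystem with equality. By Cramer's rule, $\|w\|_\infty\leq(9m+1)^q\leq(10m)^{14m}$.

Each ordinary chord appears exactly once on each of its faces. The contributions of all ordinary gaps therefore cancel, and $\|\sum_Jv(J)\|_1\leq E$. Summing the inequalities gives
$$N\leq\Bigl\langle\sum_Jv(J),w\Bigr\rangle\leq(10m)^{14m}E.$$
By (\ref{count}), $P\leq(10m)^{14m+1}\cdot200\,m(m+g)\leq L_0$, a contradiction.
\end{proof}

\subsubsection{Lowering the level}

Let $\D$ be a cutting of $\eta$ with tight balls. A bypass is {\it visible} in $\D$ if it lies in one of the balls and is attached along an edge arc in a midline. Visible bypasses occur exactly at the active points. By the uniqueness of the tight ball, $\eta^b$ depends only on the active point.

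\begin{lemma}\label{class}
Visible bypasses exist, and the structures $\eta^b$, for $b$ visible in $\D$, all lie in a single $\approx$-class $[\D]$.
\end{lemma}

\begin{proof}
Let $\alpha$ be a rich midline. It has an active point by Lemma \ref{robust}. Consecutive active points of $\alpha$ give equivalent structures, by Lemmas \ref{consecutive}(1) and \ref{exchange}. If $b$ is visible along another midline, then $\alpha$ still has an active point after $b$ is dug. This gives a bypass along $\alpha$ which is disjoint from $b$, and Lemma \ref{exchange} applies again.
\end{proof}

\begin{lemma}\label{move}
Let $\D'$ be obtained from $\D$ by one move. If the balls of $\D'$ are tight, then $[\D']=[\D]$. Otherwise $[\D]$ is the class of $*$.
\end{lemma}

\begin{proof}
This is clear for a contact isotopy. Suppose the move digs a bypass $c$ out of a ball and reattaches it from the outside along an arc $a$. Both arcs of attachment lie in faces, so they miss the midlines. Let $\alpha$ be a rich midline of $\D$.

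Suppose the balls of $\D'$ are tight. By Lemma \ref{robust}, there is a bypass along $\alpha$ in the balls which remain after $c$ is dug. It is visible in both $\D$ and $\D'$.

Otherwise, reattaching $c$ makes a tight ball overtwisted. By Lemma \ref{ball}, that ball contains a bypass $c'$ along $a$, and the layers of $c$ and $c'$ together contain an overtwisted disk. By Lemma \ref{robust}, there is a bypass $b$ along $\alpha$ in the balls which remain after both $c$ and $c'$ are dug. It is visible in $\D$, and $\eta^b$ is overtwisted.
\end{proof}

We can now prove (\ref{goal}). A tight $\eta$ of level $L$ has a cutting with tight balls, so it is a stabilization by Lemma \ref{class}. This gives surjectivity.

For injectivity, consider a chain of stabilizations and destabilizations in $X_L$ between two elements of $X_{L-1}$. It can use level $L$ in two ways.

\s\n
{\bf Case 1.} A tight $\eta$ of level $L$ is a stabilization of both $\eta'$ and $\eta''$. By Lemma \ref{rule}, $\eta$ has cuttings $\D'$ and $\D''$ with $\eta'\in[\D']$ and $\eta''\in[\D'']$. By Theorem \ref{honda}(2) they are related by moves, and all balls along the way are tight. Lemma \ref{move} gives $\eta'\approx\eta''$.

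\s\n
{\bf Case 2.} An overtwisted $\eta$ of level $L$ is a stabilization of a tight $\eta'$. By Lemma \ref{rule}, $\eta$ has a cutting $\D$ with tight balls and $\eta'\in[\D]$. By Theorem \ref{honda}(2), moves lead from $\D$ to a cutting with an overtwisted ball. Stopping at the first such cutting, Lemma \ref{move} gives $\eta'\approx*$.

\s
Thus every use of level $L$ can be removed from the chain. This proves (\ref{goal}) and Theorem \ref{main}. \qed

\section{Examples}\label{examples}

\subsection{Thickened surfaces}

Let $\Sigma$ be a closed surface of genus $h$, obtained from a $4h$-gon with one vertex $p$. Take the single arc $\{p\}\times I$ and the $2h$ vertical disks over the edges. There is one ball, with $m=4h$ rectangles, and its dual graph is a single cycle. Put $\theta=\pi/2h$. The sum in (A2) is $4h\pi-2\pi$, which exceeds $2\pi$ exactly when $h\geq2$.

So for $h\geq2$, Theorem \ref{main} classifies the tight structures on $\Sigma\times I$ for arbitrary dividing sets on the two boundary components. For $h=1$ the conclusion of the theorem is false, since $T^2\times I$ can carry infinitely many tight structures with the same boundary \cite{H1}.

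\subsection{The cost of the search}

In this section a contact handlebody is given by its balls, its disks and a configuration, with every chord and every point of the dividing set on $\bigcup\bdry D_j$ listed individually.

\begin{thm}\label{pspace}
Deciding whether a contact handlebody is tight is PSPACE-complete.
\end{thm}

We use the following theorem of Hearn and Demaine \cite{HD}. Consider a trivalent graph with two kinds of vertices, OR and AND, where each AND vertex has one distinguished {\it main} edge. An orientation is {\it legal} if no OR vertex has three outgoing edges, and no AND vertex has its main edge and another edge both outgoing. Given a legal orientation and an edge $e$, it is PSPACE-complete to decide whether $e$ can eventually be reversed, by reversing one edge at a time through legal orientations.

\begin{proof}
Configurations have polynomial size, and state transitions can be checked in polynomial time. By Theorem \ref{honda}(1) and Savitch's theorem, the problem is in PSPACE. We now reduce the problem of Hearn and Demaine to it.

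\s\n
{\bf The vertices.} We describe disjoint arcs of attachment on a tight ball by listing their points along $\Gamma$, in the notation of Section \ref{arcs}. Consider the two lists
$$y_1,\ y_2^+,\ y_1^-,\ y_2,\ y_1^+,\ y_2^-\qquad\mbox{and}\qquad y_1,\ y_2^+,\ y_1^-,\ y_2,\ y_3^+,\ y_2^-,\ y_3,\ y_1^+,\ y_3^-.$$
In each list, steps of the same sign do not cross, and all the arcs are active. Digging never makes a passive arc active, since a bypass in the smaller ball is also a bypass in the larger one.

In the first list, digging either arc makes the other passive, by $(\dagger)$. Call the first arc {\it main}, and replace the second by $k$ parallel copies. This gives a ball of type $\mathrm{AND}_k$. By $(\dagger)$, the copies can be dug one after another. So a set of its arcs can be dug if and only if it does not contain both the main arc and a copy.

The second list gives a ball of type OR. Digging its first arc leaves the other points in the order $y_2,y_3^+,y_2^-,y_3,y_2^+,y_3^-$, which is the pattern of the first list. The second list is cyclically symmetric, so exactly the proper subsets of its arcs can be dug.

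\s\n
{\bf The edges.} Each arc has a disk neighborhood with three parallel chords. Digging along its only nontrivial arc of attachment cyclically permutes three chord diagrams. Label these by $\mathbf{Z}/3$, so that the original one is $0$ and digging adds $1$. Attaching a bypass from the outside then subtracts $1$. By Lemma \ref{ball}, if the labels $0$ and $1$ both give a connected dividing set, then the label $2$ does not.

Take an OR ball or an $\mathrm{AND}_2$ ball for each vertex. For each edge, join the corresponding disks by an $I$-invariant handle, so that label $a$ at one end matches label $1-a$ at the other. (The signs of the regions can be matched by a half-turn of the disk.) Give each edge the label $1$ at its tail and $0$ at its head. A legal orientation is then a potentially allowable configuration. By the last paragraph, no bypass can be dug at a tail. So the state transitions from it are exactly the legal reversals of edges.

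\s\n
{\bf The target.} Let $e$ point from $p$ to $p'$. Remove its handle, and leave its arc at $p$ permanently dug. Add a ball $Z$ of type $\mathrm{AND}_2$ and two balls $U$, $V$ of type $\mathrm{AND}_1$. Using handles as above, direct an edge from the main arc of $Z$ to the free arc of $p'$. Direct edges from the main arcs of $U$ and $V$ to the two copies in $Z$. Finally, join the remaining arcs of $U$ and $V$ by a handle which matches label $a$ with label $-a$, both labels being $0$ initially. The component containing $Z$ is a contact handlebody of size linear in the size of the graph.

Suppose $e$ cannot be reversed. Then the main arc of $Z$ always stays dug, so its copies stay passive. Hence the main arcs of $U$ and $V$ stay dug, and their remaining arcs stay passive. Every configuration which can be reached is potentially allowable, so the handlebody is tight.

Suppose $e$ can be reversed. Then the main arc of $Z$ can be released. Dig both copies in $Z$, which releases the main arcs of $U$ and $V$. Now dig the remaining arc of $U$. This produces the label $2$ on $V$, which disconnects its dividing set. So the handlebody is overtwisted.

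The theorem follows, since PSPACE is closed under complementation.
\end{proof}

We end with the case which our method does not reach. For closed or toroidal manifolds, Proposition \ref{angled} is not available. The turns in Proposition \ref{rich} can then follow tori, compressible or not, at arbitrarily high levels. These are the tori which support the Lutz modifications of \cite{CGH}.

\begin{q}
Is tightness decidable for all compact contact 3-manifolds, and in particular for closed hyperbolic ones?
\end{q}

\vskip.2in
\n
{\it Notes:} The idea of grouping dividing arcs into parallel families, and of studying the holonomy around the resulting prisms, is due to Colin, Giroux and Honda \cite{CGH}. The quantity in (\ref{negative}) is the combinatorial area of Casson and Lackenby \cite{La}. The removal of high levels from a chain is modeled on thin position arguments such as Thompson's \cite{Th}. The five sets which can be dug in an $\mathrm{AND}_2$ ball already occur, as the five states of the genus 4 example in \cite{H2}.

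\end{document}
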